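# Counting Intersections of Circular Arcs of Arbitrary Radii

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of counting the intersections among $n$ circular arcs of arbitrary radii in the plane. The fastest known algorithm, even for full circles, takes $O(n^{3/2+\epsilon})$ time [Agarwal, Pellegrini, and Sharir, SIAM J. Comput., 1993]. The exponent $4/3$ is known for line segments and for arcs of a common radius. We give an algorithm for arbitrary radii that runs in $O(n^{4/3+\epsilon})$ expected time, for any constant $\epsilon>0$. If there are $K$ intersections, the time can be reduced to $O(n^{1+\epsilon}+K^{1/3}n^{2/3+\epsilon})$.

## 1 Introduction

Let $S$ be a set of $n$ circular arcs in the plane. We wish to count their intersections, where a pair of arcs meeting in two points contributes two. In 1993, Agarwal, Pellegrini, and Sharir [3] solved this problem in $O(n^{4/3+\epsilon})$ time when all radii are equal, and in $O(n^{3/2+\epsilon})$ time in general. Here and below, $\epsilon>0$ is an arbitrarily small constant. Wang [20] recently improved the first bound to $O(n^{4/3}\log^{16/3}n)$. To our knowledge the exponent of the second has never been improved, even for full circles.

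We show that arbitrary radii can be handled in $O(n^{4/3+\epsilon})$ expected time. The algorithm is randomized and always returns the exact count. Its exponent equals that of Erickson's $\Omega(n^{4/3})$ lower bound for Hopcroft's problem in the model of partitioning algorithms [12]. The same time suffices for the bichromatic problem, for counting intersecting or nested pairs of disks, and for answering $n$ offline disk range counting queries on $n$ points.

**Related work.** Chan and Zheng [8] count the intersections of $n$ segments in $O(n^{4/3})$ time. Chan, Cheng, and Zheng [7] extended the $O(n^{3/2+\epsilon})$ bound to algebraic arcs. Offline disk range counting can be done in $O(n^{15/11+\epsilon})$ time [1, 4].

A closely related combinatorial problem, posed by Tamaki and Tokuyama [17], is to cut curves into pieces that pairwise cross at most once. For circles, $O(n^{3/2+\epsilon})$ pieces suffice [2, 5], and Chan and Zheng [9] recently obtained $O(n^{13/9+\epsilon})$. Our analysis needs the exponent $4/3+\epsilon$ here, so we include a proof (Lemma 3). Such a bound does not by itself speed up counting. Applied to $N=n^{4/3}$ pieces with $K=n^2$ crossings, the usual intersection-sensitive bound $N^{2/3}K^{1/3}$ gives only $n^{14/9}$.

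Our main new tool is a structural property of the pairs that cross twice. Almost all such pairs can either be separated by a moderate number of cuts or be confined to small clusters of subarcs, and both can be found by sampling.

Several ingredients come from earlier work. Combining a cutting with a partition of pseudo-lines follows [1, 4, 7], although our arcs are only approximately pseudo-lines. The drawing in Section 3.6 adapts the pseudo-line duality of [4, 18]. The count of incidences between subarcs and cells in Section 3.7, and the treatment of the pairs it misses, follow Chan and Zheng [9].

**Outline.** Section 2 fixes notation and states the results we use. Section 3 presents the algorithm and its analysis. Section 4 discusses degenerate inputs and applications.

## 2 Preliminaries

We use the real RAM model, in which algebraic operations of constant degree on $O(1)$ circles take constant time. The notation $\tilde O(\cdot)$ hides factors polylogarithmic in $n$, and $O^*(\cdot)$ hides a factor $n^\gamma$ for an arbitrarily small constant $\gamma>0$. The guarantees of all randomized subroutines hold with high probability, meaning $1-n^{-c}$ for any desired constant $c$.

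**Arcs and lenses.** Until Section 4 we assume general position. The underlying circles are distinct, no two are tangent, no three are concurrent, and none passes through an endpoint or an $x$-extreme point of another arc or circle.

We cut each input arc at its $x$-extreme points. From now on, an *arc* lies on an upper or a lower semicircle and is viewed as a function of $x$. Later cuts are displaced infinitesimally so that they avoid intersection points. We call the resulting subarcs *pieces*.

Two arcs that cross twice form a *lens* $e$. Its interval $J_e$ is the range of abscissas between the two crossings. Its *upper arc* is the one that is higher outside $J_e$. Cutting either arc inside $J_e$ *destroys* the lens. A set of arcs has *lens degree* at most $\kappa$ if each arc forms a lens with at most $\kappa$ others.

A set of lenses is a *packing* if any two that share an arc have disjoint intervals. A number $d\in[1,3]$ is *admissible* if every packing among $m$ arcs has $O(m^{1+1/d})$ lenses. Trivially, $d=1$ is admissible.

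**Boxes and layers.** A *box* consists of a set of red objects and a set of blue objects, and represents all pairs between them. Its *size* is the number of objects. Its *width* is the largest number of them met by a vertical line. The *weight* of a family of boxes of sizes $m_i$ is $\sum_i m_i^{4/3}$.

A *layer* is a partition of all red-blue pairs of pieces into boxes, each labeled *active* or *passive*, such that every piece belongs to $\tilde O(1)$ boxes. If pieces are cut further, the new pieces inherit their boxes, and widths do not increase. The common refinement of $O(1)$ layers is again a layer.

We use the following consequence of range trees. Suppose each object of one color has a point in $\mathbb R^2$, and each object of the other color has $\tilde O(1)$ axis-parallel rectangles. Then the pairs can be partitioned into boxes, each object belonging to $\tilde O(1)$ of them, so that in each box either all pairs or no pairs are containments.

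**Known results.**

**Theorem 1** (cuttings [19]). *For $m$ circular arcs with $K$ intersections and $1\le r\le m$, the plane can be divided in $O(mr)$ time into $O(r^2)$ pseudo-trapezoids, each crossed by at most $m/r$ arcs. Their number is also $O(r^{1+\epsilon}+Kr^2/m^2)$, and the time is also $O(mr^\epsilon+Kr/m)$.*

**Theorem 2** (Pach and Tóth [15]). *Suppose a graph with $m$ vertices is drawn so that $X$ pairs of nonadjacent edges cross an odd number of times. Then its vertices can be split into two sets of size at least $m/3$ that are joined by $O\big(\log m\,(X+\sum_v\deg(v)^2)^{1/2}\big)$ edges.*

**Theorem 3** (Saranurak and Wang [16]). *Given a graph with $m$ edges and $0<\phi<1$, one can partition its vertices in $O(m\log^4m/\phi)$ time so that, with high probability, each part induces a graph of conductance at least $\phi$ and $O(\phi m\log^3m)$ edges join different parts.*

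When many graphs are involved, we apply Theorem 3 to their disjoint union, padded to at least $n$ edges.

**Theorem 4** (Guth and Katz [13]). *For $m$ points in $\mathbb R^3$ and $h\ge1$, there is a nonzero polynomial $P$ of degree $O(h)$ such that each connected component of $\{P\neq0\}$ contains at most $m/h^3$ of the points.*

*Pseudo-parabolas* are graphs of continuous functions on $\mathbb R$ that pairwise cross at most twice.

**Theorem 5** ([2], in the form of [9, Fact 2.8]). *Let $E$ be a packing of red-blue lenses among $m$ pseudo-parabolas. Assign a point in the plane to each red curve and a triangle to each blue curve. Suppose that a pair crosses twice whenever its point lies in its triangle, and that this containment holds for every pair in $E$. Then $|E|=O(m^{4/3+\epsilon})$.*

## 3 The algorithm

By recursively halving $S$, it suffices to count the intersections between red arcs and blue arcs.

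### 3.1 Algorithm overview

Let $k=n^\delta$ for a small constant $\delta>0$. We cut the arcs into $O(kn)$ pieces and construct $O(1)$ layers whose active boxes have width about $n/k^3$. The remaining pairs are cut more finely and sorted by the parity of their number of crossings. This gives three types of intersections.

1. Intersections in active boxes. These form about $k^4$ subproblems of size about $n/k^3$.
2. Other intersections, between pieces that cross once. These are counted directly (Section 3.3).
3. Other intersections, between pieces that cross twice. We choose the layers so that these are rare (Section 3.5), and then they fit into very small subproblems (Section 3.4).

### 3.2 Three basic lemmas

**Lemma 1.** *Let $d$ be admissible and $r\ge1$. Any $m$ arcs can be cut, in $\tilde O(mr^d)$ time, into $\tilde O(rm)$ pieces of lens degree at most $m/r^d$.*

**Proof.** Let $\kappa=m/r^d$. Mark each pair independently with probability $p=\min\{1,c\log n/\kappa\}$. Consider the lenses in order of their right endpoints, and call a lens *live* if it is not yet destroyed when its turn comes. If it is live and marked, cut both of its arcs just before its right endpoint. Only marked pairs need to be examined, which gives the running time.

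If $p=1$, all lenses are destroyed. The live ones form a packing, so there are $O(m^{1+1/d})=\tilde O(rm)$ cuts.

Suppose $p<1$. The mark of each live lens is independent of the past. Hence, with high probability, each piece belongs to at most $\kappa$ unmarked live lenses, and these are exactly the surviving lenses. Live lenses that overlap on an arc begin on the same piece, so each live lens overlaps at most $2\kappa$ others.

Let $Y$ be the number of live lenses. Sample the arcs with probability $\pi=1/(4\kappa)$. A live lens appears in the sample, without any live lens that overlaps it, with probability at least $\pi^2/2$. The lenses for which this happens form a packing. Therefore $Y=O(\kappa^2(m/\kappa)^{1+1/d})=O(\kappa rm)$, and the number of cuts is $O(pY+\log n)=\tilde O(rm)$. $\square$

The next lemma is a form of shallow cutting [14]. We also use its mirror image.

**Lemma 2.** *Given $m$ arcs and $\kappa\ge1$, in $\tilde O(m+m^2/\kappa)$ time we can partition the arcs into $\tilde O(1)$ classes and, for each class, divide the plane into $\tilde O(1+m/\kappa)$ vertical slabs with the following properties. Each slab has a list of $\tilde O(\kappa)$ arcs of the class, and each arc is in $\tilde O(1)$ lists. If at most $\kappa$ arcs of a class pass through or below a point, then all of them are in the list of the slab containing the point.*

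**Proof.** Sample the arcs with probability $\min\{1,\log n/\kappa\}$. Call the $\ell$-th level of the sample the *roof*, where $\ell=c\log n$; the roof is $+\infty$ where there are fewer than $\ell$ sampled arcs. With high probability, every point as in the statement lies under the roof.

Draw vertical lines through the endpoints of the sampled arcs and through the vertices of their first $\ell$ levels. There are $\tilde O(1+m/\kappa)$ lines [11]. For each slab, list all arcs that meet the region under the roof. This region has constant complexity and meets at most $\ell$ sampled arcs, so the list has length $\tilde O(\kappa)$.

The lists have total length $\tilde O(m)$, so half of the arcs are in $\tilde O(1)$ lists each. Make these arcs a class and repeat with the others. $\square$

**Lemma 3.** *Every $d\in[1,3)$ is admissible.*

We prove Lemma 3 in Section 3.7.

### 3.3 Counting type (2) intersections

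The parity of the number of crossings is determined by comparing endpoints with arcs. A box of points and arcs is *uniform* if all its points are above all its arcs, or all are below.

**Lemma 4.** *Suppose we are given points in a vertical slab and arcs spanning the slab, $m\le n^{O(1)}$ objects in all, with no point on an arc. In $O^*(m^{4/3})$ time we can partition the point-arc pairs into uniform boxes of weight $O^*(m^{4/3})$.*

**Proof.** The *area* of a box is its number of pairs. We begin with a claim.

*Claim. Let $\kappa,r\ge1$. Suppose there are $p$ points and $a\le\kappa r^2$ spanning arcs of lens degree at most $\kappa$. In $\tilde O(r^{O(1)}(a+p))$ time, we can partition the pairs into uniform boxes and other boxes, the latter having total size $\tilde O(a+rp)$ and total area $\tilde O(\kappa rp)$.*

If $a<128\kappa$, a single box suffices. Otherwise we show how to dispose of half of the arcs, and then repeat.

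Sample $s=\lfloor\sqrt{a/(128\kappa)}\rfloor$ points. The *pattern* of an arc is the set of sampled points above it. With high probability, two arcs with the same pattern have $\tilde O(p/s)$ points between them. Arcs that pairwise cross at most once cannot shatter three points, so they have at most $2s^2$ patterns.

Next sample $16s^2$ arcs. Among those forming no lens with another sampled arc, choose one *core* for each pattern that occurs. An arc is *served* if it forms no lens with a sampled arc and has the pattern of a core. Add one more random arc to the sample. It forms a lens with a sampled arc with probability at most $1/8$. By symmetry, it is the only lens-free member with its pattern with probability at most $1/8$. In all other cases it is served. Hence after $O(\log n)$ trials we find a sample that serves half of the arcs. Group the served arcs by pattern.

Fix a point $z$. We show that at most $s+1$ groups have their core below $z$ and a member above $z$. Take two such groups, with cores $c_1,c_2$ and members $f_1,f_2$ above $z$. Each of $c_1-f_2$ and $f_1-c_2$ changes sign at most once. They have opposite signs at the abscissa of $z$, and equal signs at each sampled point where the two patterns differ. So this common sign is constant to the left of $z$, constant to the right of $z$, and not the same on the two sides. Consequently, the number of pattern points left of $z$ minus the number right of $z$ is different for the two groups. This quantity takes at most $s+1$ values.

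For a point $z$ above the core of a group, let $b$ be the number of members above $z$. We detect $b=0$ from the upper envelope of the group, and such points go into a uniform box. For each other point, sampling gives a power of two $b'\geq\max\{b,\kappa\}$ with $b'=O(b+\kappa)$. Apply the mirror image of Lemma 2 to the group with parameter $b'$. The points with this parameter in a slab form a uniform box with the unlisted arcs of the class, and one further box with the listed arcs. Points below the core are treated symmetrically.

There are $O(sp)$ point-group pairs with $b>0$, and the sum of $b$ over them is $\tilde O(ap/s)=\tilde O(\kappa sp)$. As $s\le r$, the claim follows.

To prove the lemma, fix $\gamma>0$. Choose $d<3$ with $d(1/3+\gamma)>1$, and let $r$ be a small power of $m$. Cut the arcs by Lemma 1 into $\tilde O(rm)$ pieces of lens degree at most $\kappa=m/r^d$. Also compute the cutting of Theorem 1 for the uncut arcs. For each pseudo-trapezoid, build a segment tree on the abscissas of its points and insert all pieces.

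At a node of this tree, the pieces that miss the pseudo-trapezoid give two uniform boxes. At most $m/r\le\kappa r^2$ pieces remain, and we apply the claim to them. Over all nodes of all trees there are $\tilde O(rm)$ such pieces and $\tilde O(m)$ points. So the nonuniform boxes have total size $\tilde O(rm)$ and total area $\tilde O(\kappa rm)$. Splitting both sides of each into sets of at most $\kappa$ objects gives subproblems of sizes $m_i\le2\kappa$ and total size $\tilde O(rm)$.

If $m\ge n^\gamma$, then
$$\sum_i m_i^{4/3+\gamma}=\tilde O\big(r^{1-d(1/3+\gamma)}\big)\,m^{4/3+\gamma}\le\tfrac12m^{4/3+\gamma}.$$
The time and weight spent outside the recursion are $r^{O(1)}m^{4/3}\le m^{4/3+\gamma}$. For $m<n^\gamma$ we use brute force. Summing over the levels of recursion proves the lemma. $\square$

A box of pieces is *odd* if each of its pairs crosses exactly once. It is *even* if all pieces of one color span the $x$-range of the box and pass above both endpoints of every piece of the other color, or all pass below them.

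**Lemma 5.** *Given $m\le n^{O(1)}$ red and blue arcs, in $O^*(m^{4/3})$ time we can construct odd and even boxes of their pieces, of weight $O^*(m^{4/3})$, such that each red-blue intersection occurs in exactly one box.*

**Proof.** A hereditary segment tree [10] gives boxes of total size $\tilde O(m)$, each clipped to a slab that is spanned by one of its colors. Apply Lemma 4 to the spanning pieces and the left endpoints of the other pieces. Within each resulting box, apply it again to the right endpoints. Two pieces cross at most twice, so the final boxes are odd or even. $\square$

The number of intersections in an odd box is its number of pairs.

### 3.4 Counting type (3) intersections

**Lemma 6.** *Suppose an even box of size $m$ has at most $\kappa^2$ crossing pairs, where $\kappa\ge1$. In $\tilde O(m+m^2/\kappa)$ time, its intersections can be partitioned among boxes of size $\tilde O(\min\{m,\kappa\})$ and total size $\tilde O(m)$.*

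**Proof.** By sampling, find $O(\kappa)$ *heavy* pieces such that every other piece crosses at most $2\kappa$ pieces of the opposite color. The pairs involving heavy pieces split into $O(1+m/\kappa)$ boxes of size $O(\kappa)$. Now remove the heavy pieces.

Say the red pieces pass above the blue endpoints. A red piece that passes through or below a point of a blue piece must cross that blue piece. Thus every point of a blue piece has at most $2\kappa$ red pieces through or below it. Similarly, every point of a red piece has at most $2\kappa$ blue pieces through or above it.

Apply Lemma 2 with parameter $2\kappa$ to the red pieces, and its mirror image to the blue pieces. For each red class and each blue class, overlay their slabs. For each resulting slab, output its two lists, clipped to the slab. Each intersection occurs in exactly one of these $\tilde O(1+m/\kappa)$ boxes. $\square$

### 3.5 Constructing the layers

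An *$(\alpha,\beta)$-system* consists of a set $R$ of red arcs, a set $B$ of blue arcs, and a packing $E$ of red-blue lenses whose upper arcs are red. Each red arc must belong to at most $\alpha$ lenses of $E$, and each blue arc to at most $\beta$. The *volume* of the system is $\alpha|R|+\beta|B|$. Reflection in the $x$-axis lets us exchange the roles of the colors.

Let $d$ be admissible, let $q=(d-1)/2$, and let $L$ be a positive power of $n$.

**Lemma 7.** *Consider an $(\alpha,\beta)$-system of volume $V\le\mu$. Let $t\ge1$ satisfy $Lt^2\le\alpha,\beta\le\mu/t^2$, and suppose $R$ has lens degree at most $\mu/(\alpha t^2)$. Put*
$$\beta'=\beta/t,\qquad \mu'=L^4\mu/t^2.$$
*In $V(Lt)^{O(1)}$ time we can cut $R$ into $\tilde O(|R|)$ pieces and $B$ into $\tilde O(t|B|)$ pieces, and construct three layers, such that:*

*(a) all but $\tilde O(V/L)$ lenses of $E$ lie in active boxes;*

*(b) each active box, with the lenses of $E$ in it, is an $(\alpha,\beta')$-system of volume at most $\mu'$, and its blue pieces have lens degree at most $\mu'/(\beta't^{2q})$.*

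The proof is in Section 3.6 and does not use Lemma 3.

By (b), we can apply Lemma 7 again to each active box, with the colors exchanged and with $t^q$ in place of $t$. We call a constant number $N$ of such steps a *cascade*. Put
$$T=t^{1+q+\dots+q^{N-1}}.$$
A cascade divides $\alpha\beta$ by $T$ and multiplies the volume bound $\mu$ by $L^{4N}/T^2$. The total volume remains $\tilde O(V)$, and $\tilde O(V/L)$ lenses are lost. Choosing one of the three layers at each step gives $3^N$ layers on the common refinement of all cuts. Their active boxes are those of the last step. In our applications, $\alpha$, $\beta$, $\mu/\alpha$, and $\mu/\beta$ are large enough for the numerical hypothesis to hold throughout.

A lens is *resolved* if it is destroyed or lies in an active box. In the next two lemmas there are $n$ arcs, and $k=n^\delta$ for a sufficiently small constant $\delta>0$. Exponents written $O(1)$ do not depend on $\delta$.

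**Lemma 8.** *For each $\epsilon>0$ there is $\eta\in(0,1/2)$ with the following property. Given a packing of at most $k^3n$ red-blue lenses, in $k^{O(1)}n$ time we can find $O(kn)$ cuts and $O(1)$ layers, with active boxes of width at most $n/k^{3-\epsilon}$, that resolve all but $k^{3-\eta}n$ of these lenses.*

**Proof.** We treat the two possible colors of the upper arc separately, so assume that it is red. Choose an even $N$ with $(3N-8)/(N+4)\ge3-\epsilon$. Define $t$ by $k=t^{N/2+2}$, and let $L=t^{1/(8N)}$. By Lemma 3, we may take $d\ge2$ so close to $3$ that $T\ge t^{N-1}$.

Apply Lemma 1 to the red arcs with $r=t$. Make further cuts, between consecutive lenses, to obtain a $(k^3/t,k^3)$-system. Its volume is at most some $\mu$ with $k^3n\le\mu=\tilde O(k^3n)$. Its red lens degree is at most $n/t$, as Lemma 7 requires.

Run a cascade of $N$ steps. At the end $\alpha,\beta\ge k^3/t^{N/2+1}$. Hence there are $\tilde O(t^{N/2+1}n)\le kn$ pieces. Each active box has size at most
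$$\frac{L^{4N}\mu}{T^2}\cdot\frac{t^{N/2+1}}{k^3}\le\frac n{t^{3N/2-4}}\le\frac n{k^{3-\epsilon}},$$
and this bounds its width after refinement. Only $\tilde O(k^3n/L)$ lenses are lost. $\square$

We now pass from a packing to the set of all lenses.

**Lemma 9.** *Let $\epsilon,A>0$ be constants. In $k^{O(1)}n$ time we can find $O(kn)$ coarse cuts, $O(1)$ layers on the resulting pieces with active boxes of width at most $n/k^{3-\epsilon}$, and $O(k^4n)$ additional fine cuts, such that at most $(n/k^A)^2$ red-blue lenses are unresolved.*

**Proof.** Let $U$ be the set of currently unresolved lenses. While $|U|>(n/k^A)^2$, we can sample from $U$ by testing random pairs. We stop when this sampling becomes too slow. It suffices to describe a round that multiplies $|U|$ by $O(k^{-\eta})$.

First sample $k^4n$ lenses of $U$. Cut both arcs of each just before its right endpoint; these are fine cuts. Fix a point of an arc, and order the lenses of $U$ on that arc that contain the point by their right endpoints. With high probability one of the first $\tilde O(|U|/(k^4n))$ is sampled, and its cut destroys all later ones. So every point of every arc lies in $\tilde O(|U|/(k^4n))$ surviving lenses. Of two overlapping intervals, one contains the left endpoint of the other. Therefore only $\tilde O(|U|^2/(k^4n))$ pairs of surviving lenses coincide or overlap on a common arc.

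Next take a second sample of $k^3n$ lenses of $U$. In expectation, $\tilde O(k^2n)$ of its surviving members overlap another surviving member. We redraw, at most $O(\log n)$ times, until this bound holds up to a factor of two. Remove the destroyed and the overlapping members, and apply Lemma 8 to the remaining packing. This gives coarse cuts and layers, and leaves $O(k^{3-\eta}n)$ members of the second sample unresolved.

The set of lenses resolved by an output of Lemma 8 can be described with $\tilde O(kn)$ bits. It suffices to give the position of each cut among the crossings on its arc, and the active boxes of each piece. Fix a description that, together with the fine cuts, leaves more than $ck^{-\eta}|U|$ lenses unresolved, where $c$ is a large constant. By Chernoff's bound, it does as well on the second sample as our output with probability $\exp(-\Omega(k^{3-\eta}n))$. A union bound excludes all such descriptions. $\square$

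### 3.6 Proof of Lemma 7

Let $\kappa=\mu/(\alpha t^2)\ge1$. Apply Lemma 1 to $B$ with $r=t$, and cut further so that each blue piece has at most $\beta'$ lenses of $E$. We call these pieces *blocks*. Their lens degree is at most $|B|/t^d\le\mu'/(\beta't^{2q})$, as (b) requires.

Cut the red arcs by a segment tree. Each cut destroys at most one lens of $E$, so we lose $\tilde O(|R|+t|B|)=\tilde O(V/L)$ lenses. We treat each level of the tree separately and take the union of the resulting partitions. Thus we may assume that each red piece spans exactly one of several disjoint slabs. The *key* of a red piece is the pair (slab, height of its left endpoint), ordered lexicographically.

We will build three layers with *candidate* boxes, and declare a candidate active if its volume is at most $\mu'$. As a layer has total volume $\tilde O(V)$, only $\tilde O(V/\mu')$ candidates are not active. It is therefore enough to assign all but $\tilde O(V/L)$ lenses to candidates containing them, with at most $\mu'/L$ lenses per candidate.

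**Pivots.** Consider a block of a blue arc $g$. Among the red pieces that form a lens of $E$ with an earlier block of $g$, the one with the largest key is the *left pivot* of the block. Among those for later blocks, take the ones in the leftmost slab; the one with the highest right endpoint is the *right pivot*. Either pivot may be absent.

A lens of the block is *shaded* if its red piece is in the slab of a pivot and lies below that pivot at both ends. Otherwise it is *regular*.

**Observation 1.** *Let $f_1,f_2$ be the red pieces of regular lenses in an earlier and a later block of $g$. Then $f_1$ has the smaller key, and $f_1,f_2$ do not form a lens.*

**Proof.** This is clear if the slabs differ. Otherwise, the left pivot $f_0$ of the later block is in the same slab. We have $f_0<g<f_2$ inside the lens of $f_0$, and $f_2<g<f_0$ inside the later lens of $f_2$. If $f_2$ started below $f_0$, they would cross twice and $f_2$ would also end below $f_0$. Its lens would then be shaded. So $f_2$ starts above $f_0$, and hence above $f_1$. Symmetrically, $f_1$ ends above $f_2$. Thus they cross exactly once. $\square$

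**Shaded lenses.** We use one layer for the left pivots and one for the right pivots. Let $f_0$ be the pivot of a block, and let $z$ be a point of $f_0$ inside its lens with $g$. The red pieces in the same slab that lie below $f_0$ at both ends form $\tilde O(1)$ canonical subsets of a range tree. Any of them that passes above $z$ forms a lens with $f_0$, so at most $\kappa$ do. The red piece of every lens of the block shaded by $f_0$ passes above $z$, because it is above $g$ there.

Apply the mirror image of Lemma 2 to each canonical subset. For each class and slab, make a candidate from the list and the blocks that use this subset and have $z$ in this slab. A candidate has $\tilde O(\kappa)$ red pieces, and hence $\tilde O(\mu/t^2)\le\mu'/L$ lenses. Range trees on the endpoint ranks and on the slab indices partition the remaining pairs into passive boxes.

**Regular lenses.** Let $G$ be the bipartite graph whose vertices are the red pieces and the blocks, and whose edges are the regular lenses. We omit isolated vertices.

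**Observation 2.** *$G$ has a drawing in which $O(V\mu/t^2)$ pairs of nonadjacent edges cross an odd number of times.*

**Proof.** For each block choose a uniformly random incident edge as its *anchor*. Label each red vertex by itself, and each block by the red piece of its anchor. Place the vertices on a horizontal line in order of the keys of their labels, breaking ties arbitrarily.

Draw each edge of a blue arc $g$ as an $x$-monotone curve. It passes above an intermediate vertex if the label of that vertex goes below $g$ somewhere, and below the vertex otherwise. By Observation 1, edges from different blocks of $g$ have disjoint horizontal spans. So it remains to consider two different blue arcs $g,g'$. We regard them as $-\infty$ outside their domains.

For an edge $e$ of $g$ with red piece $f$, define a *winner* and a generic *witness* abscissa $x_e$ as follows. The other blue arc is the *loser*.

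- If $f$ never goes below $g'$, then $g$ wins, and $x_e$ is inside $J_e$.
- Otherwise $g'$ wins, and $x_e\notin J_e$ is chosen with $f(x_e)<g'(x_e)$. If there is no such abscissa, $e$ is *exceptional*.

Edges of $g'$ are treated symmetrically. At the witness of a nonexceptional edge, the winner is above $f$ and the loser is below $f$. Moreover, $f$ can go below the loser only if $e$ belongs to the loser, and then only inside $J_e$.

An edge $e$ of $g$ and an edge $e'$ of $g'$ *conflict* if their red pieces coincide or form a lens, or if $x_e\in J_{e'}$, or if $x_{e'}\in J_e$.

Let $e_1,e_2$ be nonexceptional, nonconflicting edges from different blocks of $g$ or $g'$. Suppose that they have different winners, and that their red pieces $f_1,f_2$ have increasing keys. We claim that
$$x_{e_1}<x_{e_2}.\tag{1}$$
This is clear for different slabs, so assume that the slab is the same. At $x_{e_1}$, the piece $f_1$ is below the winner of $e_1$, which is the loser of $e_2$. So $f_1<f_2$ there, unless $e_2$ belongs to that blue arc and $x_{e_1}\in J_{e_2}$. If the two edges belong to different blue arcs, this would be a conflict. If they belong to the same one, then also $x_{e_1}\in J_{e_1}$, contrary to $E$ being a packing. Symmetrically, $f_2<f_1$ at $x_{e_2}$. The two pieces cross only once, by Observation 1 or by the absence of a conflict. As $f_1$ starts lower, (1) follows.

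Now select at most one edge from each block of $g$ and $g'$. Each selected edge gives two *terms*: the edge itself, placed at its red endpoint, and the anchor, placed at its block endpoint. If two nonadjacent selected edges cross an odd number of times, then the terms at the two ends of their common span have different winners. These common spans are pairwise disjoint. Hence $D$ such pairs yield a sequence of at least $D$ terms, ordered from left to right, whose winners alternate.

Any 22 consecutive terms of this sequence contain an exceptional edge or a conflict. Otherwise, start at the first term and advance seven times, each time by one position, or by three if the next term is from the same block. By (1), we get eight increasing abscissas at which the higher of $g,g'$ alternates. This is impossible, since $g$ and $g'$ have at most two crossings and four endpoints. So $D\le22(1+Z)$, where $Z$ counts the exceptional terms and the conflicting pairs of terms.

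Make the selection at random, independently for different blocks, so that each edge is selected with probability exactly $1/\beta'$. Averaged also over the anchors, an edge occurs as a term at most $2/\beta'$ times. Thus the expected number of odd pairs between all edges of $g$ and all edges of $g'$ is
$$O\big(\beta'^2+\beta'\cdot\#\{\text{exceptional edges}\}+\#\{\text{conflicts}\}\big).$$
We sum over $g,g'$. For a fixed red piece and a fixed $g'$, at most one edge is exceptional. For fixed $e$ and $g'$, at most one edge $e'$ of $g'$ has $x_e\in J_{e'}$. The sum is therefore
$$O\big(\beta'^2|B|^2+\beta'|R||B|+|E|\kappa\alpha+|E||B|\big)=O(V\mu/t^2).$$
Some choice of anchors achieves this bound. $\square$

Apply Theorem 3 to $G$ with $\phi=1/L$, losing $\tilde O(V/L)$ edges. The parts are the candidates of the third layer. A binary tree on their indices partitions the other pairs. The drawing is needed only in the analysis.

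Suppose part $i$ has $m_i>0$ edges. Within this part, attach $\deg(v)$ new leaves to each vertex $v$, without creating crossings. A split as in Theorem 2 either cuts $m_i/3$ leaf edges, or has original degree sum at least $m_i/6$ on both sides. In either case it cuts $\Omega(m_i/L)$ edges. Also $\sum_v\deg(v)^2\le|E|(\alpha+\beta)=O(V\mu/t^2)$. Theorem 2 and Observation 2 now give
$$\sum_i m_i^2=\tilde O(L^2V\mu/t^2).$$
So the parts with more than $\mu'/L=L^3\mu/t^2$ edges have only $\tilde O(V/L)$ edges in total. This proves Lemma 7.

### 3.7 Proof of Lemma 3

We need one more way to split a system. Suppose that, within each color, all arcs lie on upper semicircles or all lie on lower semicircles.

**Lemma 10.** *Let $d$ be admissible. Consider such an $(\alpha,\beta)$-system of volume $V\le\mu$, and let $h\ge1$ satisfy $Lh^2\le\beta$ and $h^6\le\mu/\alpha$. Put $\beta'=\beta/h^2$ and $\mu'=L\mu/h^3$. After discarding*
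$$\tilde O(V/L)+h^{O(1)}\cdot O^*\big((|R|+|B|)^{4/3}\big)$$
*lenses, we can distribute the rest among $(\alpha,\beta')$-systems of total volume $\tilde O(V)$. Each has volume at most $\mu'$ and blue lens degree at most $\mu'/(\beta'h^{2q})$.*

**Proof.** Apply Lemma 1 to $B$ with $r=h$, and call the pieces blocks. This destroys $\tilde O(V/L)$ lenses of $E$ and gives the required lens degree.

Give a radius a positive sign for an upper semicircle and a negative sign for a lower one. Represent a red arc by its center and signed radius, a point $(o',\rho')\in\mathbb R^3$. Small perturbations preserve the packing, so we may assume that these points are generic. Apply Theorem 4 to them, and call the components of $\{P\ne0\}$ *cells*. Only $O(h^3)$ of the points lie on $\{P=0\}$. After another perturbation, all lie in cells, with $O(\mu/(\alpha h^3))$ in each.

Let $\sigma=1$ if the red semicircles are lower and the blue ones are upper, and $\sigma=-1$ otherwise. (Red upper and blue lower semicircles form no lens with a red upper arc.) Consider a blue arc with center $o$ and signed radius $\rho$, and put
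$$w(o',\rho')=\rho-\rho'-\sigma|o'-o|.$$
A lens is symmetric about the line through the two centers. So for a lens of $E$ we have $w>0$ and $o'=o+\sigma|o'-o|\,u$, where $u$ is the upward unit normal at the midpoint of its blue side.

For a block, let $W$ be the open wedge of points $o+\sigma su$, where $s>0$ and $u$ is an upward unit normal at an interior point of the block. The block is *incident* to a cell if the cell contains a point with $o'\in W$ and $w=0$.

The surface $w=0$ is a cone, and $\{P=0\}$ divides it into $O(h^2)$ components. The wedges of the blocks of the blue arc determine disjoint sectors of the cone. Each sector is bounded by two rays, and a ray meets $O(h)$ cells. A component that meets a sector either meets one of these rays or lies within the sector. Hence a blue arc with $b$ blocks accounts for $O(h^2+hb)$ incidences. In total there are $\tilde O(h^2|B|)$.

For each cell, form a system from its red arcs and copies of its incident blocks. With $O(h^2|B|)$ further cuts in total, every blue piece has at most $\beta'$ lenses. The total volume is then $\tilde O(V)$. Each system has $O(\mu/h^3)$ lenses, so discarding the systems of volume greater than $\mu'$ costs $\tilde O(V/L)$ lenses.

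It remains to count the *stray* lenses, whose block is not incident to the cell of their red arc. Extend every semicircle by tangent rays of slopes $\pm M$, for a sufficiently large $M$. The resulting curves are pseudo-parabolas. The extended red curve goes below the extended blue curve whenever $o'\in W$ and $w>0$. For $\sigma=-1$ this follows by comparing their tangent lines with normal $u$, and for $\sigma=1$ it holds because the disks overlap.

In each lens of $E$, the red curve is above the blue curve at both infinities. A range tree partitions the pairs with this property into boxes of near-linear total size. Within such a box, $o'\in W$ and $w>0$ imply that the curves cross twice.

Refine the cells by a cylindrical algebraic decomposition [6] into $h^{O(1)}$ prisms. We may assume that all red points lie in open prisms. The base $\tau$ of a prism meets each vertical line of the plane in an interval, and so does $W$. Thus $\tau\cap W$ has $h^{O(1)}$ components, and they have disjoint $x$-projections.

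Consider the component containing the red center of a stray lens. Over this component the prism is connected and avoids $w=0$, so $w>0$ throughout. Intersect $W$ with the vertical slab of the component, clip it to a bounding box, and triangulate it. Assign a slightly shifted copy of the blue curve to each triangle. Theorem 5 now applies to the red arcs of each prism in each range-tree box. It bounds the number of stray lenses by $h^{O(1)}O^*((|R|+|B|)^{4/3})$. $\square$

Let $d^*$ be the supremum of the admissible numbers, and suppose that $d^*<3$. For $d<3$ we have
$$2-\frac4d-\Big(\frac3d-1\Big)\frac q{1-q}=1-\frac3d<0.$$
So we can fix constants $N$ and $c>0$ such that, for all $d$ near $d^*$,
$$2-\frac4d-\Big(\frac3d-1\Big)(q+\dots+q^N)\le-c.\tag{2}$$
Let $h=n^\delta$, where $\delta>0$ is sufficiently small in terms of $N$ and $d^*$. Define $L$ by $L^{8N+2}=h^{c/2}$. Choose an admissible $d$ satisfying (2) and $1/d<1/d^*+c\delta/8$.

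For arbitrarily large $n$, there is a packing $E$ of $\Omega(n^{1+1/d^*-c\delta/8})$ lenses among $n$ arcs. Color the arcs at random and keep a constant fraction of $E$, so that all upper arcs are red and each color uses one kind of semicircle. Let $\Delta=|E|/n$. With $O(n)$ cuts we get a $(\Delta,\Delta)$-system of volume $O(|E|)$.

Apply Lemma 10, and then a cascade of $N$ steps that starts with the colors exchanged and $t=h^q$. Here $T=h^{q+\dots+q^N}$. This divides $\alpha\beta$ by $h^2T$ and multiplies the volume bound by $L^{4N+1}/(h^3T^2)$. Repeat the whole procedure on each resulting system with the roles of the colors reversed. At the end,
$$\alpha=\beta=\frac{\Delta}{h^2T},\qquad \mu=O\Big(\frac{L^{8N+2}\,n\Delta}{h^6T^4}\Big).$$
The number of discarded lenses is $\tilde O(|E|/L)+h^{O(N)}O^*(n^{4/3})$. This is $o(|E|)$, since $d^*<3$ and $\delta$ is small.

The final systems have sizes $m_i=O(L^{8N+2}n/(h^4T^3))$, with $\sum_i m_i=\tilde O(h^2Tn)$. As $d$ is admissible, (2) gives
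$$|E|=O\Big(\sum_i m_i^{1+1/d}\Big)=\tilde O\big(n^{1+1/d}h^{c/2}h^{2-4/d}T^{1-3/d}\big)=\tilde O\big(n^{1+1/d-c\delta/2}\big).$$
This contradicts the size of $E$ and proves Lemma 3.

### 3.8 Putting it all together

Fix a small $\epsilon>0$. Let $\theta=4/3+\epsilon$ and $A=7/\epsilon$, and let $k=n^\delta$ for a sufficiently small $\delta$. Apply Lemma 9 and take the common refinement of its layers, using only the coarse cuts. A box of the refinement is active if it lies in an active box of some layer. The boxes have total size $\tilde O(kn)$, and each red-blue intersection occurs in exactly one of them.

In each active box, draw a vertical line after every $\lceil n/k^{3-\epsilon}\rceil$ endpoints. This gives subproblems of size $O(n/k^{3-\epsilon})$ and total size $\tilde O(kn)$. The sum of the $\theta$-th powers of their sizes is
$$\tilde O\big(n^\theta k^{1-(3-\epsilon)(1/3+\epsilon)}\big)=\tilde O(n^\theta/k^{\epsilon}).$$

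In the passive boxes, make the fine cuts and apply Lemma 5. The time and the resulting weight are $O^*((k^4n)^{4/3})=O(k^6n^{4/3})$. Count the intersections in the odd boxes directly.

Every crossing pair in an even box is an unresolved lens. We can therefore apply Lemma 6 to each even box with $\kappa=n/k^A$. For the resulting subproblems, the sum of the $\theta$-th powers of the sizes is
$$\tilde O(\kappa^\epsilon\cdot k^6n^{4/3})=\tilde O(n^\theta/k).$$

Altogether, the subproblems satisfy $\sum_i n_i^\theta\le n^\theta/2$ for large $n$. The nonrecursive work is $k^{O(1)}n^{4/3}=O(n^\theta)$. Let $n_0$ be the original input size. We recurse until the size drops below $n_0^\epsilon$, and then use brute force. The total time is $O(n_0^{4/3+2\epsilon})$, and all probabilistic guarantees hold together with high probability in $n_0$.

The count depends on random choices only through Lemma 2, which needs certain points and pieces to lie under the roofs. We check this by comparing each of them with each slab, within the stated time bounds. If a check fails or the time limit is exceeded, we restart. Rescaling $\epsilon$ gives our result.

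**Theorem 6.** *For any constant $\epsilon>0$, the number of intersections among $n$ circular arcs of arbitrary radii in the plane can be computed in $O(n^{4/3+\epsilon})$ expected time. The same holds for the number of intersections between red arcs and blue arcs.*

### 3.9 A further improvement

The reduction used by Wang [20] for unit arcs also applies here.

**Theorem 7.** *If the arcs have $K$ intersections, then $K$ can be computed in $O(n^{1+\epsilon}+K^{1/3}n^{2/3+\epsilon})$ expected time.*

**Proof.** Apply Theorem 1 with $r=n^2/(n+K)$. In $O(n^{1+\epsilon})$ time we get $O(r^{1+\epsilon})$ pseudo-trapezoids, each containing $O(1+K/n)$ clipped arcs. Apply Theorem 6 in each, and count the intersections on the boundaries directly. Since $K$ is unknown, we try successive powers of two, each with its corresponding time limit and $O(\log n)$ attempts. The bound follows after rescaling $\epsilon$. $\square$

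## 4 Concluding remarks

We have shown that the exponent $4/3$ for counting circular arc intersections does not require equal radii. For equal radii, Wang's algorithm [20] remains faster by a subpolynomial factor and is deterministic. We do not obtain the exponent $4/3$ for general algebraic arcs. Lemma 7 uses the fact that two arcs cross at most twice, and Lemma 10 uses the fact that a circle has three parameters.

**Degenerate inputs.** In general we count the common points of each pair of arcs that lie on distinct circles. When halving $S$, keep the arcs of one circle together. Extend all arcs infinitesimally. Count once after increasing all red radii by a much smaller infinitesimal, and once after decreasing them. In both cases, follow this by a still smaller generic perturbation. A transversal intersection contributes one to each count. A tangency contributes two to one count and zero to the other. The average of the two counts is therefore the answer.

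**Disk range counting.** A point lies in a disk exactly when it is below the upper semicircle and above the lower one. A segment tree and two applications of Lemma 4 partition the containments between $n$ points and $n$ disks into boxes of weight $O(n^{4/3+\epsilon})$. This gives the number of points in every disk in $O(n^{4/3+\epsilon})$ expected time.

**Intersecting and nested disks.** In general position, a disk $D$ lies inside a disk $D'$ exactly when the leftmost point of $D$ is in $D'$ and the two circles do not cross. Partition the pairs satisfying the first condition as above, and use Theorem 6 in each box to subtract the crossing pairs. Thus the nested pairs, and with them the edges of the intersection graph of $n$ arbitrary disks, can be counted in $O(n^{4/3+\epsilon})$ expected time.
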